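\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathscr O}
\newcommand{\BB}{\mathscr B}
\newcommand{\AAA}{\mathscr A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bb}{\mathfrak b}
\newcommand{\bS}{\mathbf S}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Cr}{Cr}
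\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\trdeg}{trdeg}

\def \ge {\geqslant}
\def \le {\leqslant}

\title[Finite simple subgroups of Cremona groups]{On finite simple subgroups of Cremona groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find, up to finitely many exceptions in each rank, all finite simple subgroups of the Cremona groups over an algebraically closed field of any positive characteristic. To this end we show that a finite group acting birationally on a separably uniruled variety preserves a separable fibration with fibers of bounded degree.
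\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By Jordan's theorem, a general linear group in characteristic zero has only finitely many non-abelian finite simple subgroups up to isomorphism. In positive characteristic the groups of Lie type provide infinite series, and these are the only ones.

\begin{theorem}[{see \cite[Theorem~0.2]{LP}}]
\label{theorem:LP}
Let $\Bbbk$ be a field of characteristic $p>0$. A non-abelian composition factor of a finite subgroup of $\GL_n(\Bbbk)$ either is of Lie type in characteristic $p$, or has order bounded in terms of~$n$.
\end{theorem}

One would like to have a similar statement for the Cremona group $\Cr_n(\Bbbk)=\Bir(\PP^n_\Bbbk)$. In characteristic zero it follows from the next result.

\begin{theorem}[{\cite[Theorem~1.8]{PS}, \cite{Birkar}}]
\label{theorem:PS}
If $\Bbbk$ has characteristic zero, then each finite subgroup of $\Cr_n(\Bbbk)$ has a normal abelian subgroup whose index is bounded in terms of~$n$.
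\end{theorem}

For $n=3$ the finitely many non-abelian simple groups which occur are listed in~\cite{Prokhorov}. In positive characteristic, Y.\,Chen and C.\,Shramov treated the case of the plane.

\begin{theorem}[{\cite[Theorem~1.6]{CS1}, \cite{CS2}}]
\label{theorem:CS}
If $\Bbbk$ has characteristic $p>0$, then each finite group $G\subset\Cr_2(\Bbbk)$ has a normal abelian subgroup of order prime to $p$ whose index does not exceed $J\cdot|G_{(p)}|^3$, where $G_{(p)}$ is a Sylow $p$-subgroup and $J$ is an absolute constant. For $p\ge 7$, $p=5$, and $p=3$ the best values of $J$ are $7200$, $168$, and $10$, respectively.
\end{theorem}

The exponent $3$ is forced here by the groups of Lie type. Theorems~\ref{theorem:PS} and~\ref{theorem:CS} both rest on resolution of singularities, the equivariant Minimal Model Program, and boundedness of Fano varieties. These tools are not available in arbitrary dimension and characteristic. We refer to~\cite{Jiang} for boundedness of threefolds in large characteristic, and to~\cite{Haution} for restrictions on groups of prime power order acting on smooth projective varieties. We are not aware of a published analog of Theorem~\ref{theorem:LP} for $\Cr_n(\Bbbk)$ with $n\ge 3$ in positive characteristic.

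In this paper we determine exactly which large simple groups occur, for all $n$ and $p$. For an adjoint simple algebraic group $\bS$, let $v(\bS)$ be the least codimension of a proper parabolic subgroup:
$$
\begin{array}{c|cccccccc}
\bS & \mathrm A_r & \mathrm B_r,\ \mathrm C_r & \mathrm D_r\ (r\ge 4) & \mathrm G_2 & \mathrm F_4 & \mathrm E_6 & \mathrm E_7 & \mathrm E_8\\ \hline
v(\bS) & r & 2r-1 & 2r-2 & 5 & 15 & 16 & 27 & 57
\end{array}
$$
A non-abelian finite simple group $S$ is \emph{of Lie type in characteristic $p$} if $S\cong[\bS^\phi,\bS^\phi]$ for such a group $\bS$ in characteristic $p$ and a Frobenius map $\phi$, that is, an endomorphism with a power equal to a standard Frobenius. We let $v_p(S)$ be the least value of $v(\bS)$ among these presentations.

\begin{theorem}
\label{theorem:main}
For every $n$ there is a constant $J(n)$ with the following property. Let $\Bbbk$ be a field of characteristic $p>0$, and let $G\subset\Cr_n(\Bbbk)$ be a finite group. Let $S_1,\ldots,S_m$ be its non-abelian composition factors of order greater than $J(n)$, listed with multiplicities. Then all $S_i$ are of Lie type in characteristic $p$, and
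\begin{equation}\label{eq:main}
v_p(S_1)+\ldots+v_p(S_m)\le n.
\end{equation}
The same holds for finite subgroups of $\Bir(X)$, where $X$ is a separably rationally connected variety of dimension $n$ over $\bar\Bbbk$. Conversely, if $\Bbbk$ is algebraically closed, and simple groups $S_i$ of Lie type in characteristic $p$ satisfy~\eqref{eq:main}, then $S_1\times\ldots\times S_m$ embeds into~$\Cr_n(\Bbbk)$.
\end{theorem}

Thus, over an algebraically closed field, a non-abelian finite simple group $S$ with $|S|>J(n)$ embeds into $\Cr_n(\Bbbk)$ if and only if it is of Lie type in characteristic $p$ and $v_p(S)\le n$. For $n=3$ these are the groups $\PSL_2$, $\PSL_3$, $\PSL_4$, $\PSU_3$, $\PSU_4$, and $\PSp_4$ over finite fields of characteristic $p$, and the Suzuki groups if $p=2$. In the extremal case we can also describe the action.

\begin{theorem}
\label{theorem:rigidity}
Let $X$ be a separably rationally connected variety of dimension $n$ over an algebraically closed field of characteristic $p>0$. Let $S\subset\Bir(X)$ be a non-abelian finite simple group with $|S|>J(n)$ and $v_p(S)=n$. Then $X$ is rational, and it is $S$-equivariantly birational to a projective homogeneous space of a connected linear algebraic group on which $S$ acts biregularly.
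\end{theorem}

Both results follow from a geometric theorem, which replaces the Minimal Model Program and boundedness of Fano varieties at once.

\begin{theorem}
\label{theorem:fibration}
For every $n$ there is a constant $N(n)$ with the following property. Let $X$ be a separably uniruled variety of dimension $n$ over an algebraically closed field $\Bbbk$ of positive characteristic, and let $G\subset\Bir(X)$ be a finite group. Then there exist a $G$-invariant subfield $\EE\subset\Bbbk(X)$ with $\trdeg_\Bbbk\EE<n$, and a geometrically integral subvariety $Z\subset\PP^s_\EE$ not contained in a hyperplane, such that
$$
\EE(Z)=\Bbbk(X),\qquad s\le N(n),\qquad \deg Z\le N(n),
$$
and $G$ acts on $Z$ by semilinear projective transformations.
\end{theorem}

If $X$ is separably rationally connected, then so is the base of this fibration. Hence $X$ is $G$-birational to a tower of separable fibrations with bounded fibers. Separability is essential for this induction, see Example~\ref{example:Fermat}.

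The proof of Theorem~\ref{theorem:fibration} has three steps. First, among the invariant divisors with large Seshadri constant we choose one of least degree on a free rational curve. This is a form of the termination of adjunction of Castelnuovo and Enriques, and it uses the trace argument of Musta\c{t}\u{a} and Schwede~\cite{MS}. Second, we show that the sections with high multiplicity at a general point cut out the fibers of a fibration of bounded degree. Such base loci were studied in characteristic zero in \cite{EKL}, \cite{Nakamaye}, \cite{HK}, and~\cite{AI} by means of differentiation; we extract $p$-th roots instead. Third, we make the fibration separable. We enlarge the function field of the base as in the construction of the least subfield over which an extension is separable, see \cite{DM} and~\cite{Anscombe}. The main point is to show that if this process exhausted the field $\Bbbk(X)$, then the divisor chosen at the first step would not be minimal.

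\smallskip

Section~\ref{section:examples} contains examples, and Section~\ref{section:preliminaries} deals with models and Seshadri constants. The first step is made in Section~\ref{section:polarization}, the second in Sections~\ref{section:base-loci} and~\ref{section:base}, and the third in Section~\ref{section:inseparable}. Section~\ref{section:groups} supplies the group theory, and Section~\ref{section:proof} concludes the proofs.

From now on $\Bbbk$ is algebraically closed of characteristic $p>0$, unless stated otherwise. Varieties are irreducible and reduced, and subfields of function fields contain $\Bbbk$. A \emph{model} of a field is a variety with this function field. The letters $q$ and $Q$ stand for powers of $p$, and $\mathfrak a^{[q]}$ is the ideal generated by the $q$-th powers of the elements of an ideal $\mathfrak a$. A non-constant morphism $\ell$ from $\PP^1$ to a smooth variety $U$ is a \emph{free} (respectively, \emph{very free}) curve if $\ell^*T_U$ is nef (respectively, ample). We call a variety \emph{separably uniruled} (respectively, \emph{separably rationally connected}) if it has a smooth, not necessarily complete, model with a free (respectively, very free) curve. For smooth projective varieties this agrees with the usual notions, see~\cite[Chapter~IV]{Kollar}.

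\section{Examples}
\label{section:examples}

This section shows that our statements cannot be improved in several natural directions.

\begin{example}\label{example:flags}
Let $S_i\subset\bS_i(\Bbbk)$ be simple groups of Lie type, and let $X_i$ be a flag variety of $\bS_i$ of dimension $v(\bS_i)=v_p(S_i)$. The varieties $X_i$ are rational. If~\eqref{eq:main} holds, then $S_1\times\ldots\times S_m$ acts faithfully on a rational variety $X_1\times\ldots\times X_m\times\PP^j$ of dimension~$n$.
\end{example}

\begin{example}
For $n\ge 6$ the alternating group $\mathfrak A_{n+3}$ is not of Lie type. It acts faithfully on the moduli space of $n+3$ ordered points of $\PP^1$, which is rational of dimension $n$. So exceptions in Theorem~\ref{theorem:main} are unavoidable.
\end{example}

\begin{example}\label{example:Fermat}
Let $p$ be odd. The Fermat surface of degree $q+1$ in $\PP^3$ is unirational by~\cite{Shioda}. It carries a faithful action of $S=\PSU_4(\mathbf F_q)$, and $v_p(S)=3$. Thus Theorem~\ref{theorem:main} fails for varieties that are only inseparably dominated by rational ones.
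\end{example}

\section{Preliminaries}
\label{section:preliminaries}

Here we gather what we need about models and Seshadri constants. A general deformation of a free curve $\ell$ on a smooth variety $U$ avoids a given subset of codimension $2$, and is not contained in a given divisor, see~\cite[\S II.3]{Kollar}. In particular, effective divisors have non-negative degree on $\ell$. Also, $K_U\cdot\ell<0$.

\begin{lemma}\label{lemma:models}
Let $X$ be a variety with function field $\KK$, and let $\EE\neq\Bbbk$ be a subfield of~$\KK$.
\begin{itemize}
\item[(i)] If $X$ is separably uniruled, then any finite group $G\subset\Bir(X)$ acts biregularly on a normal projective model whose smooth locus contains a free curve.
\item[(ii)] For any smooth model $U$ of $\KK$ there is a smooth model $Y$ of $\EE$ such that the map $f\colon U\dasharrow Y$ is defined in codimension $1$, and the image of every prime divisor has codimension at most~$1$.
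\item[(iii)] If $X$ is separably rationally connected and $\KK/\EE$ is separable, then the models of $\EE$ are separably rationally connected.
\end{itemize}
\end{lemma}

\begin{proof}
Finitely many divisorial valuations can be realized by prime divisors on a normal projective model dominating a given one. Let $X_0$ be a smooth model with a free curve. All but finitely many of its prime divisors appear on any given model, so all of them appear on some normal projective model $X_1$. The group $G$ acts on the normalization of the closure of the image of the map $X_1\dasharrow X_1^{|G|}$ with components $g\in G$. Outside a subset of codimension $2$, the variety $X_0$ embeds into this normalization. Deforming the curve, we get~(i).

The restriction of a divisorial valuation to $\EE$ is trivial or divisorial. Hence in the same way the non-trivial restrictions of the valuations of all prime divisors of $U$ appear on one normal projective model of $\EE$. Its smooth locus satisfies~(ii). If $\KK/\EE$ is separable, then $T_U\to f^*T_Y$ is generically surjective. So $f$ maps a general deformation of a very free curve to a very free curve, which gives~(iii).
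\end{proof}

Let $U$ be the smooth locus of a normal projective variety of dimension $n$ with function field $\KK$. For $\QQ$-divisors on $U$ we write $D\le D'$ if $D'-D$ is $\QQ$-linearly equivalent to an effective one. For a non-zero finite-dimensional $\Bbbk$-subspace $V\subset\KK$, set
$$
\Delta(V)=-\sum_w\Big(\min_{\varphi\in V}w(\varphi)\Big)\cdot w,
$$
where $w$ runs over the prime divisors of $U$, identified with their valuations. Then $\Delta(V)\ge 0$ and $\Delta(VV')=\Delta(V)+\Delta(V')$. Multiplication of $V$ by a function does not change the class of $\Delta(V)$.

Let $V\subset\EE\subset\KK$, and let $y$ be a smooth point of a model of $\EE$. We say that $V$ \emph{separates $s$-jets} at $y$ if, after division by one of its elements, $V$ is contained in $\OO_y$ and surjects onto $\OO_y/\mm_y^{s+1}$. This condition is open in $y$, and it implies that $V^j$ separates $js$-jets.

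\begin{definition}
For a subfield $\EE\neq\Bbbk$ of $\KK$ and a $\QQ$-divisor $D$ on $U$, let $\eps_\EE(D)$ be the supremum of the ratios $s/m$, where $m>0$ is rational, such that some $V\subset\EE$ with $\Delta(V)\le mD$ separates $s$-jets at a general point of a model of $\EE$. We write $\eps=\eps_\KK$.
\end{definition}

The function $\eps_\EE$ is monotone and homogeneous; it equals $-\infty$ unless $D\ge 0$. For a curve $C$ on a model of $\EE$ which is not contained in the base locus of $V$, let $\deg_VC$ be the degree of the moving part of $V$ on the smooth complete model of~$C$.

\begin{lemma}\label{lemma:curves}
Let $y$ be a smooth point of a model of $\EE$, let $1\in V\subset\OO_y$, and let $\mu$ be a positive integer. Suppose that $\deg_VC\ge\mu\cdot\mult_yC$ for all curves $C$ through $y$. Then $\eps_\EE(\Delta(V))\ge\mu$. The assumption holds if $y$ is an isolated common zero of the elements of $V\cap\mm_y^\mu$.
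\end{lemma}

\begin{proof}
The map given by $V$ is quasi-finite at $y$. Let $Y_V$ be the normalization in $\EE$ of the closure of its image, and let $\AAA$ be the pull-back of $\OO(1)$ to $Y_V$. By Zariski's main theorem a neighborhood of $y$ embeds into $Y_V$. The ample bundle $\AAA$ has Seshadri constant at least $\mu$ at $y$. By \cite[Theorem~5.1.17]{Lazarsfeld}, whose proof is valid in any characteristic, the space $V_j=H^0(Y_V,\AAA^j)\subset\EE$ separates $(\mu-o(1))j$-jets at $y$. Since $V$ generates $\AAA$ and $Y_V$ is complete, one has $\Delta(V_j)=j\Delta(V)$. This proves the first assertion. For the second one, use an element of $V\cap\mm_y^\mu$ which does not vanish identically on~$C$.
\end{proof}

In particular, if $\KK/\EE$ is finite, then
\begin{equation}\label{eq:finite}
\eps(D)\ge\eps_\EE(D).
\end{equation}
The next lemma is \cite[Corollary~3.2(ii)]{MS} adapted to our setting, with the same proof.

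\begin{lemma}\label{lemma:adjoint}
If $L$ is a divisor on $U$ with $\eps(L)>2n$, then $|K_U+L|$ gives a birational map.
\end{lemma}

\begin{proof}
Choose $V\subset\KK$ separating $s$-jets at a general point, and an integer $m$ with $s>2nm$, such that $mL-\Delta(V)$ is linearly equivalent to an effective divisor. Let $Y_V$ and $\AAA$ be as above. Then $H^0(Y_V,\AAA^j)\subset H^0(U,jmL)$. Using sections that vanish at the centers on $Y_V$ of given prime divisors of $U$, we see that any divisor acquires a section after adding a large multiple of $mL$. So for some $j_0$ there are non-zero sections $\eta_i$ of $K_U+(j_0m+i)L$, where $0\le i<m$.

Let $U_1$ be a dense open subset of both $U$ and $Y_V$ on which $V$ separates $s$-jets, the map $\AAA\to\OO(mL)$ is an isomorphism, and the $\eta_i$ do not vanish. Take distinct points $x,y\in U_1$. The Seshadri constants of $\AAA$ at $x$ and $y$ are at least $s$. Hence on the blow up of these points, with exceptional divisors $E_x$ and $E_y$, the class $\AAA-t(E_x+E_y)$ is ample for $0<t<s/2$. Write a large $q$ as $(j+j_0)m+i$, and multiply the sections of $\AAA^j$ by $\eta_i$. By Serre vanishing, $H^0(U,K_U+qL)$ surjects onto $\OO/\mm_x^{(n+1)q}$ and onto $\OO/\mm_x^{nq}\oplus\OO/\mm_y^{nq}$. Thus it surjects onto $\OO/\mathfrak a^{[q]}$ for $\mathfrak a=\mm_x^2$ and $\mathfrak a=\mm_x\mm_y$.

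The trace of the $q$-th power Frobenius maps $\OO(K_U+qL)$ onto $\OO(K_U+L)$, and takes $\mathfrak a^{[q]}\OO(K_U+qL)$ to $\mathfrak a\OO(K_U+L)$. Therefore, $|K_U+L|$ separates points and tangent vectors on~$U_1$.
\end{proof}

\section{Minimal polarization}
\label{section:polarization}

In Sections~\ref{section:polarization}--\ref{section:inseparable} we work with $X$ and $G$ as in Theorem~\ref{theorem:fibration}. Let $\KK=\Bbbk(X)$, let $U$ be the smooth locus of the model from Lemma~\ref{lemma:models}(i), and let $\ell$ be a free curve on $U$. An integral divisor is called \emph{invariant} if $G$ preserves its linear equivalence class.

There are invariant divisors $L$ with $\eps(L)>2n$, and for each of them $L\cdot\ell$ is a non-negative integer. Choose $L$ for which this integer is minimal, and set
$$
M=K_U+L,\qquad P=K_U+(n+2)M.
$$

\begin{lemma}\label{lemma:minimal}
For every invariant divisor $D$ with $D\cdot\ell\le 0$ one has
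$$
\eps\Big(\frac{P}{n+3}+D\Big)\le 2n.
$$
\end{lemma}

\begin{proof}
Since $(M+D)\cdot\ell<L\cdot\ell$, we have $\eps(M+D)\le 2n$. On the other hand, $(n+3)M=P+L\ge P$.
\end{proof}

By Lemma~\ref{lemma:adjoint} there are sections $s_0,\ldots,s_n$ of $M$ such that the functions $t_i=s_i/s_0$ form a separating transcendence basis of $\KK$. Put $dt=dt_1\wedge\ldots\wedge dt_n$. The Jacobian $\eta=s_0^{n+1}dt$ is a regular section of $K_U+(n+1)M$. Set
$$
H=\operatorname{div}(s_0\eta)\in|P|,\qquad U^\circ=U\setminus H,\qquad A_m=H^0(U,\OO(mH))\subset\KK.
$$
The spaces $A_m$ are finite-dimensional and increase with $m$. The space $A_1$ contains $1,t_1,\ldots,t_n$ and generates the field $\KK$. The $t_i$ are \'etale coordinates on $U^\circ$. Each $\varphi\in\KK$ has a unique expansion
$$
\varphi=\sum_{I\in\{0,\ldots,q-1\}^n}\lambda_I(\varphi)^q\,t^I,
$$
and the additive operators $\lambda_I$ preserve the local rings of $U^\circ$.

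\begin{lemma}\label{lemma:lambda}
For every $q$ one has $\lambda_I(A_q)\subset A_2$.
\end{lemma}

\begin{proof}
Let $\varphi\in A_q$, and put $H_0=\operatorname{div}(s_0)$. The form $\lambda_I(\varphi)\,dt$ is the Frobenius trace of the form $\varphi\,t^{-I}(t_1\cdots t_n)^{q-1}dt$. The poles of the latter are bounded by $qH+(nq+1)H_0$, and thus by $q(H+(n+1)H_0)$. So the poles of $\lambda_I(\varphi)\,dt$ are bounded by $H+(n+1)H_0$. Since $\operatorname{div}(dt)=\operatorname{div}(\eta)-(n+1)H_0$, the poles of $\lambda_I(\varphi)$ are bounded by $H+\operatorname{div}(\eta)$, and thus by~$2H$.
\end{proof}

Lemma~\ref{lemma:lambda} and the rest of this section remain valid after extension of scalars to any algebraically closed field, which we omit from the notation. For a point $x\in U^\circ$ and a positive integer $a$, let $\bb_a(x)$ be the ideal sheaf on $U^\circ$ generated by
$$
\{\sigma\in A_2\mid\ord_x\sigma\ge a\},
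$$
and let $B_a(x)$ be its zero set. These sets contain $x$ and increase with~$a$.

\begin{corollary}\label{corollary:propagation}
The following assertions hold.
\begin{itemize}
\item[(i)] If $\varphi\in A_q$ and $\ord_x\varphi\ge(a+n)q$, then $\varphi\in\bb_a(x)^{[q]}$.
\item[(ii)] If $\sigma\in A_2$ and $\ord_x\sigma>(a+n)\mu$ for an integer $\mu\ge 2$, then $\ord_y\sigma\ge\mu$ for all $y\in B_a(x)$.
\end{itemize}
\end{corollary}

\begin{proof}
One has $\mm_x^{(a+n)q}\subset(\mm_x^a)^{[q]}$. So in~(i) all $\lambda_I(\varphi)$ lie in $A_2\cap\mm_x^a$, and the assertion follows. For large $q$, assertion~(i) applies to $\sigma^{\lfloor q/\mu\rfloor}$ and gives $\lfloor q/\mu\rfloor\cdot\ord_y\sigma\ge q$. This proves~(ii).
\end{proof}

We obtain a B\'ezout inequality which does not involve the volume of~$P$.

\begin{lemma}\label{lemma:Bezout}
Let $\mathfrak c\supset\bb_a(x)$ be an ideal sheaf on $U^\circ$ generated by a subspace of $A_2$. Let $W$ be an irreducible component of its zero set, let $\OO$ be the local ring of $U$ at the generic point of $W$, and let $h(m)$ be the dimension of the image of $A_m$ in $\OO/\mathfrak c\OO$. Then
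$$
\liminf_{m\to\infty}\frac{h(m)}{m^{\dim W}}\le n!\,4^n(a+n)^n.
$$
\end{lemma}

\begin{proof}
Put $d=n-\dim W$. General elements $\sigma_1,\ldots,\sigma_d$ of the given subspace generate a reduction $\mathfrak q$ of $\mathfrak c\OO$. Thus $\mathfrak c^q\OO\subset\mathfrak q^{\lfloor q/4\rfloor+1}$ for large $q$. The $\sigma_i$ form a regular sequence, so the associated graded ring of $\mathfrak q$ is a polynomial ring over $\OO/\mathfrak q$.

Choose $h(\lfloor q/2\rfloor)$ elements $\psi_j\in A_{\lfloor q/2\rfloor}$ that are linearly independent modulo $\mathfrak q$. The products $\sigma^I\psi_j$ with $|I|\le q/4$ lie in $A_q$ and are linearly independent modulo $\mathfrak q^{\lfloor q/4\rfloor+1}$. By Corollary~\ref{corollary:propagation}(i) they are linearly independent modulo $\mm_x^{(a+n)q}$. Hence
$$
h(\lfloor q/2\rfloor)\cdot\frac{(q/4)^d}{d!}\le(a+n)^nq^n
$$
for all large $q$, as required.
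\end{proof}

\section{Base loci}
\label{section:base-loci}

In this section we turn the sets $B_a(x)$ into a fibration.

We will prove Theorem~\ref{theorem:fibration} by contradiction, and so we adopt the following convention until the end of Section~\ref{section:inseparable}. We fix $n$, a sequence of triples $(\Bbbk_\nu,X_\nu,G_\nu)$, and a non-principal ultrafilter on the set of indices $\nu=1,2,\ldots$ All objects, including $p$, depend on $\nu$, which is omitted from the notation. Assertions are meant for almost all $\nu$, that is, on a set from the ultrafilter. A \emph{constant} does not depend on $\nu$. A number is \emph{bounded} if it is at most some constant for almost all $\nu$. Note that if a quantity is bounded for every choice of elements $\sigma_\nu$ of some sets $\Sigma_\nu$, then one constant bounds it on the whole of $\Sigma_\nu$ for almost all~$\nu$.

\begin{definition}
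The \emph{height} of $\varphi\in\KK$ is the least $m\ge 1$ such that $\varphi$ is a ratio of two sections of $mP$, or, equivalently, of two elements of $A_m$. A subfield $\EE\subset\KK$ is \emph{cobounded} if $[\KK:\EE(v_1,\ldots,v_r)]$ is bounded for every transcendence basis $v_1,\ldots,v_r$ of $\KK/\EE$ of bounded height.
\end{definition}

The height is $G$-invariant. It is immediate from the definition that if $\EE$ is cobounded and $\psi$ has bounded height, then $\EE(\psi)$ is cobounded.

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $\KK$. A point of $U(\Omega)$ is \emph{generic} if it lies over the generic point of $U$. The group $\Aut(\Omega/\Bbbk)$ acts transitively on such points. Let $x\in U^\circ(\KK)\subset U^\circ(\Omega)$ be the tautological point, so that the value of a function $\varphi\in\KK$ at $x$ is the scalar $\varphi\in\Omega$. The ideals $\bb_a(x)$ are defined over~$\KK$.

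\begin{proposition}\label{proposition:fibration}
There exist a $G$-invariant subfield $\FF\neq\KK$ which is algebraically closed in $\KK$, a constant $a$, and an unbounded integer $a'$ with the following property. Let $W\subset U^\circ_\Omega$ be the closure of the reduced fiber through $x$ of the map to a model of $\FF$. Then $W$ is the only irreducible component through $x$ of each of the sets $B_a(x)$ and $B_{a'}(x)$.
\end{proposition}

\begin{proof}
Put $r(j)=\dim_xB_j(x)$. This is a non-decreasing function with values between $0$ and $n$. Choose a constant $a$ for which the value $r=r(a)$, taken for almost all $\nu$, is maximal. If $r(j)=0$, then a general $\Bbbk$-point $x_0$ is isolated in $B_j(x_0)$, and $\eps(2P)\ge j$ by Lemma~\ref{lemma:curves}. By Lemma~\ref{lemma:minimal} this is impossible for $j>4n(n+3)$. Hence $r\ge 1$.

The largest $a''\le\nu$ with $r(a'')=r$ is unbounded. So is $a'=\lfloor(a''-1)/(a+n)\rfloor$. By Corollary~\ref{corollary:propagation}(ii),
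\begin{equation}\label{eq:transitivity}
B_{a'}(y)\subset B_{a''}(x)\quad\text{for all } y\in B_a(x).
\end{equation}

Let $W$ be an $r$-dimensional component of $B_a(x)$ through $x$, and let $y$ be a point of $W$ whose closure over $\bar\KK$ is $W$. Then $y$ is generic, because it specializes to $x$. Let $W'$ be any component of $B_{a'}(y)$ through $y$. The closure of $W'$ over $\bar\KK$ is irreducible and contains $W$. It lies in $B_{a''}(x)$ by~\eqref{eq:transitivity}, and so coincides with $W$. Thus $W'\subset W$. Since $y$ is conjugate to $x$, both $B_a(y)$ and $B_{a'}(y)$ have dimension $r$ at $y$. Therefore, $W$ is their only component through~$y$.

By conjugation, for every generic point $z$ the sets $B_a(z)$ and $B_{a'}(z)$ have the same unique component $W_z$ through $z$. We have shown that $W_y=W_x=W$ for all $y$ as above. The Chow coordinates of the projective closure of $W$ are fixed by $\Aut(\Omega/\KK)$, so their $q$-th powers lie in $\KK$ for some $q$. They define a rational map $\chi$ on $U$ such that a generic point $z$ satisfies $\chi(z)=\chi(x)$ if and only if $W_z=W$. Generic points are dense in every component of the fiber of $\chi$ through $x$. Hence the closure of this fiber is $W$, as a set.

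Let $\FF$ be the algebraic closure in $\KK$ of the function field of the image of $\chi$. It consists of the functions that are constant on $W$. It is $G$-invariant, because $G$ preserves $|2P|$, and so $g(W_z)$ and $W_{g(z)}$ have the same closure for $g\in G$.
\end{proof}

We keep the notation $\FF$, $a$, $a'$, $W$, and $r=\dim W$.

\begin{lemma}\label{lemma:equation}
Let $v_0,\ldots,v_r\in\KK$ have bounded height, and let $v_1,\ldots,v_r$ be algebraically independent over $\FF$. Let $\Phi\in\Omega[T_0,\ldots,T_r]$ be the irreducible equation of the image of $W$ under $(v_0,\ldots,v_r)$, with lexicographically leading coefficient $1$. Then some power $\Psi$ of $\Phi$ has bounded degree and coefficients in $\FF$. One has $\Psi(v_0,\ldots,v_r)=0$ in~$\KK$.
\end{lemma}

\begin{proof}
Write $v_i=\sigma_i/\sigma$ with $\sigma_i,\sigma\in A_c$ for a constant $c$. Let $\OO$ be the local ring of $U_\Omega$ at the generic point of $W$. The function $\sigma$ is a unit of $\OO$, since it does not vanish at $x$. The kernel of the homomorphism
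$$
\Omega[T_0,\ldots,T_r]\to\OO/\bb_a(x)\OO,\qquad T_i\mapsto v_i,
$$
is primary with radical $(\Phi)$. So it is generated by a power $\Psi$ of $\Phi$. The polynomials of degree at most $m$ are mapped into the image of $\sigma^{-m}A_{cm}$, and their image has dimension $\deg\Psi\cdot m^r/r!+O(m^{r-1})$. Hence $\deg\Psi$ is bounded by Lemma~\ref{lemma:Bezout}.

Since $W$ is the only component of $B_a(x)$ through the $\KK$-point $x$, the primary component of $\bb_a(x)$ along $W$ is defined over $\KK$. Thus the coefficients of $\Psi$ lie in $\KK$. If $y$ is generic and $W_y=W$, then an automorphism of $\Omega/\Bbbk$ taking $x$ to $y$ preserves $W$, and so fixes $\Psi$. This means that the coefficients of $\Psi$, regarded as functions, take the same values at $x$ and $y$. Therefore, they lie in $\FF$. Evaluation at $x\in W$ gives the last assertion.
\end{proof}

\begin{lemma}\label{lemma:degree}
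If every element of $A_1$ has degree at most $\delta$ over a subfield $\EE\subset\KK$, then $[\KK:\EE]\le\delta^{n+1}$. In particular, $\FF$ is cobounded.
\end{lemma}

\begin{proof}
Let $\KK_s$ be the separable closure of $\EE$ in $\KK$. A general element of $A_1$ distinguishes all $\EE$-embeddings of $\KK$ into $\bar\KK$, so $[\KK_s:\EE]\le\delta$. If $q\ge 1$ is the largest power of $p$ not exceeding $\delta$, then $\KK^q\subset\KK_s$, and so $[\KK:\KK_s]\le q^n$. The second assertion follows from the first one and Lemma~\ref{lemma:equation}.
\end{proof}

\section{Functions on the base}
\label{section:base}

In this section we assume that $p$ is bounded and $\FF\neq\Bbbk$, and show that $P$ is very positive along the base of our fibration.

Let $\Omega^*$ be the ultraproduct of the fields $\Omega$; it is algebraically closed. The elements of $\KK$ of bounded height form a subfield $\KK^{\mathrm b}\subset\Omega^*$.

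\begin{lemma}\label{lemma:algebraic}
An element of $\KK$ which is algebraic over $\KK^{\mathrm b}$ has bounded height.
\end{lemma}

\begin{proof}
Let $c_e\varphi^e+\ldots+c_0=0$, where $c_j\in A_m$, $c_e\neq 0$, and $m$ is bounded. For every valuation $w$ one has $w(c_e\varphi)\ge\min_jw(c_j)$. Hence $c_e\varphi\in A_m$.
\end{proof}

The point $x$ is smooth on $W$, since its closure over $\bar\FF$ is $W$. Renumber the $t_i$ so that $u=(t_1,\ldots,t_r)$ gives local coordinates on $W$ at $x$. For $\sigma\in A_2\subset\KK$, let $\Phi_\sigma$ and $\Psi_\sigma$ be the polynomials provided by Lemma~\ref{lemma:equation} for $(\sigma,u)$.

\begin{lemma}\label{lemma:heights}
The coefficients of $\Psi_\sigma$ have bounded height.
\end{lemma}

\begin{proof}
The completed local ring of $U_\Omega$ at $x$ is $\Omega[[\xi]]$, where $\xi_i=t_i-t_i(x)$. The Taylor series of $\varphi\in\KK$ is $\tau(\varphi)=\sum\partial_I(\varphi)\xi^I$, where $\partial_I$ are the Hasse derivatives. For $q>|I|$ the operator $\partial_I$ is $\KK^q$-linear, so
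$$
\partial_I(\varphi)=\sum_{I'}\lambda_{I'}(\varphi)^q\,\partial_I(t^{I'}).
$$
Since $p$ is bounded, Lemma~\ref{lemma:lambda} shows that $\partial_I(\varphi)$ has bounded height for $\varphi\in A_2$ and constant $I$. Thus, taking the ultraproduct coefficientwise, we get $\tau(\varphi)\in\KK^{\mathrm b}[[\xi]]$.

For a constant $j\ge a$, the ultraproduct of the images of $\bb_a(x)$ in $\Omega[[\xi]]/(\xi)^j$ is an ideal of $\Omega^*[[\xi]]/(\xi)^j$. It is generated by the intersection of $(\xi)^a$ with the span of finitely many series $\tau(\varphi)$, $\varphi\in A_2$. Therefore, the inverse limit $\hat\bb\subset\Omega^*[[\xi]]$ of these ideals is invariant under $\Gamma=\Aut(\Omega^*/\KK^{\mathrm b})$.

The formal germ of $W$ at $x$ is given by equations $\xi_i=g_i(\xi_1,\ldots,\xi_r)$, $i>r$. Their ultraproducts generate a prime ideal $\hat{\mathfrak p}\supset\hat\bb$ with quotient $\Omega^*[[\xi_1,\ldots,\xi_r]]$. By Lemma~\ref{lemma:Bezout}, the ideal $\bb_a(x)+(\xi_1,\ldots,\xi_r)$ has bounded colength at its isolated zero $x$. By Nakayama's lemma, $\hat\bb+(\xi_1,\ldots,\xi_r)$ then contains a power of $(\xi)$, so that $\dim\Omega^*[[\xi]]/\hat\bb\le r$. Hence $\hat{\mathfrak p}$ is a minimal prime of $\hat\bb$, and its $\Gamma$-orbit is finite.

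Since $\Phi_\sigma$ has bounded degree, it defines an irreducible polynomial over $\Omega^*$. The polynomial relations between $\tau(\sigma),\tau(t_1),\ldots,\tau(t_r)$ modulo $\hat{\mathfrak p}$ form a prime ideal which contains $\Phi_\sigma$ and contains no non-zero polynomial in $T_1,\ldots,T_r$. So this ideal is $(\Phi_\sigma)$. It follows that the $\Gamma$-orbit of $\Phi_\sigma$ is finite, that is, its coefficients are algebraic over $\KK^{\mathrm b}$. It remains to apply Lemma~\ref{lemma:algebraic} to the coefficients of~$\Psi_\sigma$.
\end{proof}

\begin{proposition}\label{proposition:base}
There is a $G$-invariant cobounded subfield $\EE_0\neq\Bbbk$, generated by elements of bounded height, such that $\eps_{\EE_0}(P)$ is unbounded.
\end{proposition}

\begin{proof}
Let a constant $h$ bound the heights of the coefficients of all $\Psi_\sigma$, $\sigma\in A_2$. Let $\EE_0$ be generated by the elements of $\FF$ of height at most $h$. This field is $G$-invariant. By Lemma~\ref{lemma:degree} the degree $\delta=[\KK:\EE_0(u)]$ is bounded. Hence $[\FF:\EE_0]$ is bounded, and $\EE_0$ is cobounded. For general $\sigma\in A_1$ the extension $\KK/\EE_0(u,\sigma)$ is purely inseparable, and the hypersurface $\Psi_\sigma=0$ is geometrically irreducible. So $\FF/\EE_0$ is purely inseparable.

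Let $f\colon U\dasharrow Y$ be the map to a smooth model of $\EE_0$, and put $d=\dim Y$. Choose a dense open subset of $U^\circ$ on which $\pi=(f,u)$ is a finite flat morphism of degree $\delta$ onto an open subset $\mathscr V\subset Y\times\mathbb A^r$. Take a general $\Bbbk$-point $x_0$, put $y=f(x_0)$, and let $W_0$ be the closure of the reduced fiber over $y$. By Proposition~\ref{proposition:fibration}, it is an irreducible component of both $B_a(x_0)$ and $B_{a'}(x_0)$. Put
$$
\Sigma=\{\sigma\in A_2\mid\ord_{x_0}\sigma\ge a'\},\qquad \mu=\lfloor(a'-1)/(a+n)\rfloor.
$$
By Corollary~\ref{corollary:propagation}(ii), the elements of $\Sigma$ have order at least $\mu$ at all points of $W_0$. Choose $c\in\Bbbk^r$ so general that $(y,c)\in\mathscr V$ and $\pi^{-1}(y,c)$ avoids the other components of $B_{a'}(x_0)$. For $\sigma\in\Sigma$, let $\varphi_\sigma\in\OO_{Y,y}$ be the restriction to $Y\times\{c\}$ of the norm of $\sigma$ under~$\pi$.

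In the semilocal ring over $(y,c)$, the $\delta$-th power of the radical lies in the ideal generated by $\mm_{(y,c)}$. Hence
$$
\ord_y\varphi_\sigma\ge\lfloor\mu/\delta\rfloor.
$$
For $y'\neq y$ in some neighborhood of $y$, the finite set $\pi^{-1}(y',c)$ does not meet $B_{a'}(x_0)$. So $\varphi_\sigma(y')\neq 0$ for general $\sigma\in\Sigma$. Choosing $\sigma_1,\ldots,\sigma_d\in\Sigma$ one after another, we make $y$ an isolated common zero of the $\varphi_{\sigma_i}$.

Let us check that $\varphi_\sigma$ has bounded height. The polynomial $\Psi_\sigma(T_0,u)$ is a power of an irreducible element of $\EE_0[u][T_0]$. Let $e$ be its degree in $T_0$, and let $\psi(u)$ be its leading coefficient. Since $\sigma$ is integral over the local ring of $\EE_0[u]$ at $c$, Gauss' lemma gives $\psi(c)\neq 0$. Therefore,
$$
\varphi_\sigma^e=\pm\big(\Psi_\sigma(0,c)/\psi(c)\big)^\delta,
$$
and Lemma~\ref{lemma:algebraic} applies.

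Thus the span $V$ of $1,\varphi_{\sigma_1},\ldots,\varphi_{\sigma_d}$ satisfies $\Delta(V)\le mP$ for a constant $m$. By Lemma~\ref{lemma:curves} we have $\eps_{\EE_0}(P)\ge\lfloor\mu/\delta\rfloor/m$, which is unbounded.
\end{proof}

\section{Inseparable fibrations}
\label{section:inseparable}

The aim of this section is to pass to a separable fibration.

Let $\EE\subset\KK$ be a $G$-invariant subfield of transcendence degree $d\ge 1$. Let $q\ge p$ be such that $\KK^q\EE$ is separable over $\EE$. Denote by $\EE'$ the field generated over $\EE$ by the ratios of the Pl\"ucker coordinates, in a basis of $\EE^{1/q}$ over $\EE$, of the kernel of the $\KK$-linear map
\begin{equation}\label{eq:kernel}
\KK\otimes_\EE\EE^{1/q}\to\KK^{1/q}.
\end{equation}
The field $\EE'\subset\KK$ is $G$-invariant. If $\EE'=\EE$, then the kernel is spanned by elements of $\EE^{1/q}$, and so is zero. In this case $\KK/\EE$ is separable.

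The next result says that positivity passes from $\EE$ to $\EE'$ with the help of a divisor of non-positive degree on~$\ell$.

\begin{proposition}\label{proposition:step}
There is an invariant divisor $\Theta$ with $\Theta\cdot\ell\le 0$ such that, for every positive integer $\mu$ and every $\QQ$-divisor $D$ with $\eps_\EE(D)>2dq^{d+1}\mu$, one has
$$
\eps_{\EE'}(2D+\mu\Theta)\ge\mu.
$$
\end{proposition}

\begin{proof}
Let $f\colon U\dasharrow Y$ be as in Lemma~\ref{lemma:models}(ii). We disregard subsets of codimension $2$ in $U$. For $Q=qz$, where $z$ is a power of $p$, let $\BB_Q$ be the image of $f^*\OO_Y^{1/Q}$ in $\OO_U^{1/Q}$. Let $\rho\le q^d$ be the rank of $\BB_q$, and set
$$
\Theta=2q\,c_1(\BB_q)+\rho f^*K_Y.
$$
At a prime divisor $w$, the sheaves $\BB_q$ and $f^*\omega_Y$ are determined by the valuation rings $\OO_w$ and $\OO_w\cap\EE$. Hence $\Theta$ is invariant.

The pull-back of $\OO_U^{1/Q}$ under the $Q$-th power Frobenius is filtered by the powers of the ideal of the diagonal. The associated graded algebra is the quotient of $\operatorname{Sym}\Omega^1_U$ by the $Q$-th powers of linear forms. Since $\ell$ is free, the restriction of this algebra to $\ell$ is a sum of line bundles of non-positive degrees. Therefore,
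\begin{equation}\label{eq:negative}
c_1(\BB_Q)\cdot\ell\le 0.
\end{equation}
The same filtration on $Y$ gives $c_1(\OO_Y^{1/z})\sim_\QQ\frac12z^{d-1}(z-1)K_Y$.

By the choice of $q$, the fields $\KK\EE^{1/q}$ and $\EE^{1/Q}$ are linearly disjoint over $\EE^{1/q}$. Hence
$$
\BB_Q=\BB_q\otimes_{\OO_Y^{1/q}}\OO_Y^{1/Q}.
$$
This is a locally free $\BB_q$-module of rank $z^d$, and its rank over $\OO_U$ is $R=\rho z^d$. Its determinant over $\OO_U$ is the product of $(\det\BB_q)^{z^d}$ and the norm of its determinant over $\BB_q$. The pull-back of $K_Y$ under the $q$-th power Frobenius is $qK_Y$, so this norm has class $\frac{\rho}{2q}z^{d-1}(z-1)f^*K_Y$. Thus,
\begin{equation}\label{eq:Theta}
\frac{2q}{z^d}\,c_1(\BB_Q)\sim_\QQ\Theta-\frac{\rho}{z}f^*K_Y.
\end{equation}
Letting $z$ tend to infinity and using~\eqref{eq:negative}, we get $\Theta\cdot\ell\le 0$.

Now choose $V_0\subset\EE$ separating $s$-jets at a general point $y\in Y$, with $\Delta(V_0)\le mD$ and $s/m>2dq^{d+1}\mu$. The Jacobian of $d+1$ general elements of $V_0$ shows that
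\begin{equation}\label{eq:Jacobian}
-f^*K_Y\le(d+1)mD.
\end{equation}
Put $V=V_0^j$ with $j=\lceil dQ/s\rceil$. Then $V$ surjects onto $\OO_y/\mm_y^{[Q]}$, so the elements $v^{1/Q}$, $v\in V$, generate $\OO_Y^{1/Q}$ at $y$. Consider the rational sections
\begin{equation}\label{eq:wedges}
v_1^{1/Q}\wedge\ldots\wedge v_R^{1/Q},\qquad v_i\in V,
\end{equation}
of $\det\BB_Q$. Let $V'\subset\KK$ be their span divided by a non-zero one of them. Given a prime divisor $w$ of $U$, choose $v_0\in V$ with minimal $w(v_0)$. The elements $(v/v_0)^{1/Q}$ lie in $\BB_Q$ at $w$, and multiplication by $v_0^{1/Q}$ has determinant of valuation $Rw(v_0)/Q$. Hence
$$
\Delta(V')\le c_1(\BB_Q)+\frac RQ\Delta(V).
$$
Together with \eqref{eq:Theta} and \eqref{eq:Jacobian}, this gives
$$
\frac{2q}{z^d}\Delta(V')\le\Theta+\frac{\rho m(d+1+2j)}{z}D.
$$
As $z$ grows, the coefficient of $D$ tends to $2\rho dqm/s<1/\mu$. So for large $z$ we have
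\begin{equation}\label{eq:vertical}
\Delta(V')\le z^d\Big(\Theta+\frac D\mu\Big).
\end{equation}

Let $Y'$ be the closure of the image of $U$ in the Grassmann bundle over $Y$ of rank $\rho$ quotients of $\OO_Y^{1/q}$, under the map given by $\BB_q$. Then $Y'$ is a model of $\EE'$. The universal quotient $\BB$ on $Y'$ is an $\OO_Y^{1/q}$-module, because this is a closed condition. The sections~\eqref{eq:wedges} come from rational sections of the determinant of $\BB\otimes_{\OO_Y^{1/q}}\OO_Y^{1/Q}$, so $V'\subset\EE'$. These sections generate the determinant along the whole fiber $Y'_y$, where it is the $z^d$-th power of the Pl\"ucker bundle.

Take a general point $y'\in Y'$, with image $y\in Y$, and a curve $C$ through $y'$. If $C\subset Y'_y$, then $\deg_{V'}C\ge z^d\mult_{y'}C$ by the above. Otherwise some element of $V_0\cap\mm_y^s$ does not vanish on $C$, and $\deg_{V_0}C\ge s\mult_{y'}C$. Thus Lemma~\ref{lemma:curves} applies to the space $V''=(V')^sV_0^{z^d}$ and gives $\eps_{\EE'}(\Delta(V''))\ge sz^d$. By~\eqref{eq:vertical} one has $\Delta(V'')\le sz^d(\Theta+2D/\mu)$, and the assertion follows.
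\end{proof}

\begin{corollary}\label{corollary:separable}
There is a $G$-invariant cobounded subfield $\EE\subset\KK$ such that $\trdeg_\Bbbk\EE<n$ and $\KK/\EE$ is separable.
\end{corollary}

\begin{proof}
The field $\FF$ is cobounded. If $p$ is unbounded, then $\KK$ has degree less than $p$ over a purely transcendental extension of $\FF$. In this case, and also if $\FF=\Bbbk$, we take $\EE=\FF$. So assume that $p$ is bounded and $\FF\neq\Bbbk$.

Call a $G$-invariant subfield $\EE\neq\Bbbk$ \emph{admissible} if it is cobounded, is generated by elements of bounded height, and for every positive integer constant $T$ there is an invariant divisor $D$ with
$$
D\cdot\ell\le 0,\qquad\eps_\EE\Big(\frac PT+D\Big)>T.
$$
The field $\EE_0$ of Proposition~\ref{proposition:base} is admissible, with $D=0$. Every admissible field has transcendence degree less than $n$. Indeed, otherwise~\eqref{eq:finite} with $T=2n+3$ would contradict Lemma~\ref{lemma:minimal}.

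Let $\EE$ be admissible. Choose a transcendence basis $v$ of $\KK/\EE$ among the $t_i$, and a bounded $q\ge p$ with $q\ge[\KK:\EE(v)]$. Then $\KK^q\EE(v)$ is separable over $\EE(v)$, so $\KK^q\EE$ is separable over $\EE$. We claim that the corresponding field $\EE'$ is admissible.

Choose a separating transcendence basis $e_1,\ldots,e_d$ of $\EE$ among its generators of bounded height. In the bases $e^{I'/q}$ and $t^{I/q}$ the map~\eqref{eq:kernel} has matrix $(\lambda_I(e^{I'}))$. This matrix has bounded size. Its entries have bounded height: one has $\lambda_I(\sigma/\sigma')=\lambda_I(\sigma\sigma'^{\,q-1})/\sigma'$, and the proof of Lemma~\ref{lemma:lambda} gives $\lambda_I(A_{qm})\subset A_{m+1}$. Thus $\EE'$ is obtained from $\EE$ by adjoining a bounded number of elements of bounded height. In particular, it is cobounded.

Given $T$, put $\mu=T+1$ and $T'=2dq^{d+1}\mu$. Choose an invariant $D$ with $D\cdot\ell\le 0$ and $\eps_\EE(P/T'+D)>T'$. Since $T'\ge 2T$, Proposition~\ref{proposition:step} gives
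$$
\eps_{\EE'}\Big(\frac PT+2D+\mu\Theta\Big)>T,\qquad(2D+\mu\Theta)\cdot\ell\le 0.
$$
This proves the claim.

The algebraic closure in $\KK$ of a cobounded field has bounded degree over it. Among the admissible fields of maximal transcendence degree, choose $\EE$ for which this degree is minimal. Then $\EE'=\EE$, and so $\KK/\EE$ is separable.
\end{proof}

\section{Linear algebraic groups}
\label{section:groups}

In this section algebraic groups are reduced and defined over an algebraically closed field of characteristic $p$. For a connected linear algebraic group $\bH$, let $\bS_1\times\ldots\times\bS_m$ be the adjoint group of its quotient by the radical, with $\bS_j$ simple, and put $v(\bH)=\sum v(\bS_j)$.

\begin{lemma}\label{lemma:orbit}
Let $V$ be a representation of $\bH$ with solvable kernel, and let $Z\subset\PP(V)$ be an $\bH$-invariant closed subvariety not contained in a hyperplane. Then $v(\bH)\le\dim Z$. If equality holds, then $\bH$ acts transitively on~$Z$.
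\end{lemma}

\begin{proof}
Let $\bN_j\subset\bH$ be the preimage of $\bS_j$. Let $V_j$ be a quotient of $V$ of least dimension on which $\bN_j$ has non-solvable image. By minimality, $\bN_j$ does not act by scalars on any non-zero $\bH$-submodule of $V_j$. Let $Z'\subset\PP(V)\times\prod\PP(V_j)$ be the closure of the graph of the linear projections of $Z$, and let $O\subset Z'$ be a closed orbit. The stabilizer of a point of $O$ is the preimage of a product of parabolic subgroups $\mathbf P_j\subset\bS_j$.

If $\mathbf P_j=\bS_j$, then the normal subgroup $\bN_j$ fixes $O$ pointwise. So it acts by scalars on the span of the irreducible image of $O$ in $\PP(V_j)$, which is impossible. Hence $\dim Z\ge\dim O\ge v(\bH)$. In the case of equality, $Z'=O$.
\end{proof}

\begin{theorem}[{\cite[Theorem~0.5]{LP}, see also \cite{BD}}]
\label{theorem:LP-simple}
Let $\bS$ be an adjoint simple algebraic group, and let $\Gamma\subset\bS$ be a finite subgroup. Then either $\Gamma$ lies in a proper closed subgroup whose number of components is bounded in terms of the root system of $\bS$, or $[\bS^\phi,\bS^\phi]\subset\Gamma\subset\bS^\phi$ for a Frobenius map $\phi$ such that $[\bS^\phi,\bS^\phi]$ is simple.
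\end{theorem}

\begin{corollary}\label{corollary:linear}
For all $e$ and $c$ there is a number $J(e,c)$, independent of the field, with the following property. Let $\Gamma$ be a finite subgroup of a linear algebraic group $\bH$ of dimension at most $e$ with at most $c$ components. Then the non-abelian composition factors $S_i$ of $\Gamma$ of order greater than $J(e,c)$ are of Lie type in characteristic $p$, and $\sum v_p(S_i)\le v(\bH^\circ)$.
\end{corollary}

\begin{proof}
We use induction on $e$. Taking $J(e,c)\ge c$, we may replace $\Gamma$ by $\Gamma\cap\bH^\circ$, and then by its image in $\prod\bS_j$. The successive projections give a normal series of $\Gamma$ with quotients $\Gamma_j\subset\bS_j$. So we may assume that $\bH=\bS$ is adjoint and simple.

In the second case of Theorem~\ref{theorem:LP-simple}, the group $\Gamma$ has one non-abelian composition factor $S$, and $v_p(S)\le v(\bS)$. In the first case, $\Gamma$ lies in a subgroup $\bH_1$ of smaller dimension whose number of components is bounded in terms of $e$. Lemma~\ref{lemma:orbit}, applied to a flag variety of $\bS$ of dimension $v(\bS)$, gives $v(\bH_1^\circ)\le v(\bS)$. We conclude by induction.
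\end{proof}

\section{Proofs of the main results}
\label{section:proof}

It remains to assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{theorem:fibration}]
Suppose that the theorem fails for some $n$. Choose triples $(\Bbbk_\nu,X_\nu,G_\nu)$ for which its conclusion fails with the bound $\nu$. Let $\EE$ be the algebraic closure in $\KK$ of the field provided by Corollary~\ref{corollary:separable}. It is $G$-invariant and cobounded, and $\KK/\EE$ is a regular extension of transcendence degree $r\ge 1$.

The $\EE$-span of $A_1$ in $\KK$ defines a geometrically integral variety $Z\subset\PP^s_\EE$ with function field $\KK$, not contained in a hyperplane. Every $g\in G$ maps $A_1$ to its multiple by a function, so $G$ acts on $Z$ by semilinear projective transformations. General elements $\sigma_0,\ldots,\sigma_r\in A_1$ have no common zeros on $Z$. Hence
$$
\deg Z=[\KK:\EE(\sigma_1/\sigma_0,\ldots,\sigma_r/\sigma_0)]
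$$
is bounded. So is $s\le\deg Z+r-1$. This contradicts the choice of the triples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
The converse assertion is Example~\ref{example:flags}. Since $\Cr_n(\Bbbk)\subset\Cr_n(\bar\Bbbk)$, it is enough to consider a finite group $G\subset\Bir(X)$, where $X$ is separably rationally connected over an algebraically closed field. We argue by induction on $n$, the case $n=0$ being trivial.

Let $\EE$ and $Z$ be given by Theorem~\ref{theorem:fibration}. There is an exact sequence
$$
1\to G_0\to G\to\bar G\to 1,
$$
where $\bar G$ acts faithfully on $\EE$, and $G_0$ acts on it trivially. By Lemma~\ref{lemma:models}(iii) the induction hypothesis applies to $\bar G$, in dimension $n-\dim Z$.

The group $G_0$ is contained in the stabilizer $\bH\subset\PGL_{s+1}(\bar\EE)$ of $Z_{\bar\EE}$. This is the stabilizer of the Chow form of $Z$ up to a scalar. So by B\'ezout's theorem its number of components, as well as its dimension, is bounded in terms of $N(n)$. Lemma~\ref{lemma:orbit}, applied to the preimage of $\bH^\circ$ in $\GL_{s+1}$, gives
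\begin{equation}\label{eq:fiber}
v(\bH^\circ)\le\dim Z.
\end{equation}
Let $J(n)$ be the maximum of $J(n-1)$ and the corresponding number from Corollary~\ref{corollary:linear}. Then all non-abelian composition factors of $G_0$ and $\bar G$ of order greater than $J(n)$ are of Lie type in characteristic $p$. They contribute at most $\dim Z$ and $n-\dim Z$, respectively, to the sum in~\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:rigidity}]
Keep the above notation, with $G=S$. Since $\trdeg_\Bbbk\EE<n=v_p(S)$, Theorem~\ref{theorem:main} shows that $S$ does not act faithfully on $\EE$. Thus $S=G_0$. By Corollary~\ref{corollary:linear} and~\eqref{eq:fiber},
$$
n\le v(\bH^\circ)\le\dim Z\le n.
$$
Hence $\EE=\Bbbk$, and $\bH^\circ$ acts transitively on $Z$ by Lemma~\ref{lemma:orbit}. A Borel subgroup of $\bH^\circ$ has an open orbit on $Z$, and homogeneous spaces of connected solvable linear groups are rational~\cite{Rosenlicht}.
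\end{proof}

\begin{remark}
The constants $N(n)$ and $J(n)$ do not depend on $p$, but our proof gives no explicit values for them. Accordingly, it does not list the exceptions in Theorem~\ref{theorem:main}, even for $n=3$. Nor do we claim that the variety $Z$ in Theorem~\ref{theorem:fibration} can be chosen to be Fano.
\end{remark}

\end{document}
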